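\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\usepackage{enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\enuma}[1]{\begin{enumerate}[\textup{(}a\textup{)}] #1 \end{enumerate}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\val}{\mathrm{val}}

\begin{document}

\title[Finiteness properties away from $p$]{Finiteness properties of linear algebraic groups\\
away from the residual characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
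\maketitle

\begin{abstract}
Let $R$ be a nonzero commutative ring in which the prime $p$ is invertible. For every linear
algebraic group over a non-archimedean local field of residual characteristic $p$, we determine
for which $n$ its group of rational points has type $\FP_n$ over $R$. The answer is a convexity
condition on the weights in the abelianization of a maximal split unipotent subgroup.

From this we compute the finiteness length over $R$, in particular over $\Q$, of all solvable
$S$-arithmetic groups over global function fields of characteristic $p$.

The proofs rest on a vanishing theorem for the compactly supported cohomology of sheaves
attached to smooth representations of unipotent groups.
\end{abstract}

\tableofcontents

\section*{Introduction}
\noindent
The finiteness length $\phi_R(\Gamma)$ of a group $\Gamma$ over a commutative ring $R$ is the
supremum of the integers $n$ for which $\Gamma$ has type $\FP_n$ over $R$. Castellano, Weigel and
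Corob Cook \cite{CaWe,CaCo} extended this invariant to totally disconnected locally compact groups,
see also the earlier work \cite{AbTi}. It is a classical problem to compute it for $S$-arithmetic
groups and for algebraic groups over local fields.

Over number fields the first question reduces to the second, by Tiemeyer's local-global principle
\cite{Tie}. Abels \cite{Abe} characterized the compactly presented $p$-adic algebraic groups by two
conditions, one on the abelianization of a unipotent group and one on its second homology. In higher
degrees several families have been worked out, notably Abels' matrix groups \cite{AbBr,Wit} and
subgroups of Borel groups \cite{Sche}.

Over global function fields the reductive case is settled by the Rank Theorem \cite{BuWo,BKW}. For
solvable groups much less is known, see the survey \cite{Bux3}. Bux \cite{Bux2} proved that Borel
subgroups of Chevalley groups have finiteness length $|S|-1$, and Santos Rego \cite{San} extended
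this to some related groups. For metabelian groups, Bieri and Groves \cite{BiGr} conjectured that
type $\FP_n$ is equivalent to a convexity condition called $n$-tameness. That was proven in finite
rank by \AA berg \cite{Abg}, and for classes of groups in characteristic $p$ by Kochloukova
\cite{Koc} and Bux \cite{Bux1}.

In this paper we solve the local problem for all linear algebraic groups, and the problem over
function fields for all solvable groups, provided that the residual characteristic is invertible
in $R$. It turns out that tameness of the abelianization is then the only obstruction, in every
degree.\\

Let $F$ be a non-archimedean local field of residual characteristic $p$, and let $\mc G$ be a
connected linear algebraic $F$-group. (Connectedness is harmless, because $\phi_R$ does not change
on passing to an open subgroup of finite index.) Let $\mc T$ be a maximal $F$-split torus of $\mc G$.
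The quotient of $\mc G$ by its split unipotent radical $\mc R_{us}(\mc G)$ is quasi-reductive. We
choose a minimal pseudo-parabolic subgroup $\mc P$ of that quotient which contains the image of
$\mc T$, and we let $\mc U \subset \mc G$ be the preimage of $\mc R_{us}(\mc P)$. For solvable
$\mc G$ this is just $\mc R_{us}(\mc G)$.

Put $U = \mc U(F)$. We will see that the locally compact group $V = U / \overline{[U,U]}$ is a
finite direct product of subgroups $V_\rho$. They are indexed by rays $\rho = \R_{>0} \alpha$ in
$X^*(\mc T) \otimes \R$, where $\alpha = 0$ is allowed. Let $\Delta$ be the set of those $\rho$ for
which $V_\rho$ is not compact. If $F$ has characteristic zero, these are the rays through the weights
of $\mc T$ on the abelianization of $\mathrm{Lie}(\mc U)$. For $\chi \in X^*(\mc T) \otimes \R$ we define
\[
\delta_F (\chi) = \inf \{ m \geq 1 : \chi = \alpha_1 + \cdots + \alpha_m
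\text{ with each } \alpha_i \text{ in a ray from } \Delta \} ,
\]
where $\inf \emptyset = \infty$. From now on $R$ is a nonzero commutative ring with $p \in R^\times$.

\begin{thmintro}\label{thm:A} (see Theorem \ref{thm:local}) \\
The finiteness length of $\mc G(F)$ over $R$ equals $\delta_F(0) - 1$.
\end{thmintro}

In particular it does not depend on $R$. By Carath\'eodory's theorem it is either infinite or at most
the $F$-rank of $\mc G$. In characteristic $p$ one really has to abelianize the topological group
$U$ and not the algebraic group $\mc U$, see Example \ref{ex:insep}.

Next let $k$ be a global function field of characteristic $p$, let $S$ be a finite nonempty set of
places and let $\mc O_S$ be the ring of $S$-integers. A $k$-rational character of a $k$-group $\mc G$
can be restricted to a maximal split torus over any completion $k_\nu$. Thus $\delta_{k_\nu}$ is
defined on $X^*_k(\mc G) \otimes \R$.

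\begin{thmintro}\label{thm:B} (see Theorem \ref{thm:global}) \\
For every connected solvable linear algebraic $k$-group $\mc G$:
\[
\phi_R \big( \mc G (\mc O_S) \big) + 1 = \min \Big\{ \min_{\nu \in S} \, \delta_{k_\nu}(0) \, ,\;
\inf_{0 \neq \chi \in X^*_k (\mc G) \otimes \R} \, \sum_{\nu \in S} \delta_{k_\nu}(\chi) \Big\} .
\]
\end{thmintro}

The first term on the right is what a local-global principle would predict, and the second comes
from the product formula. There is no restriction on $p$, on the nilpotency class or on the weights,
and $\mc G$ may involve non-split tori and wound unipotent groups.

We do not determine the finiteness length over $\Z$ or over $\F_p$. Our formulas are upper bounds for
$\phi_\Z$, but equality can fail by an arbitrarily large amount (Example \ref{ex:Abels}). So the
assumption on $R$ cannot be dropped.\\

Let us describe the method. The structure theory of quasi-reductive groups \cite{CGP,Sol} reduces
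both theorems to groups $U \rtimes Q$, where $Q$ is a lattice of cocharacters. In Section
\ref{sec:uni} we attach a compact open subgroup $K_x \subset U$ to every point $x$ of the apartment
$A = Q \otimes \R$. A smooth $U$-representation $M$ then gives a sheaf $\mc F_M$ on $A$, whose stalks
are the coinvariants $M_{K_x}$. For the regular representation, the compactly supported cochains of
$\mc F_M$ form a complex of finitely generated permutation modules. We must find out in which degrees
it is exact. For $v \in A$, let $N_v \subset U$ be generated by the elements that are contracted in
one of the directions $\pm v$.

\begin{thmintro}\label{thm:C} (see Theorem \ref{thm:van}) \\
Let $E \subset A$ be an affine subspace. Suppose that $M$ has no nonzero $N_v$-coinvariants, for every
nonzero vector $v$ parallel to $E$. Then $H^i_c (E,\mc F_M) = 0$ for all $i > 0$.
\end{thmintro}

It follows that the homology of our complex in degree $j$ only involves quotients of $U$ whose weights
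span a space of dimension at most $j$. Under the tameness assumption these quotients are contracted by
a single cocharacter, up to a compact group, and then they contribute nothing.

Sheaves of coinvariants were introduced by Schneider and Stuhler \cite{ScSt} on the building of a
reductive group, and their results on compactly supported cohomology are the model for Theorem
\ref{thm:C}. The relation $e_y e_z e_x = e_y e_x$ between averaging operators, and the use of
alternating sums over cells, come from the work of Meyer and Solleveld \cite{MeSo}. In our setting
there is no Weyl group and no theory of cuspidal supports. Their role is taken by an induction along
a central series of $U$.

\section{Notations and preliminaries}

Algebraic groups are smooth and affine. We fix a prime $p$ and a nonzero commutative ring $R$ with
$p \in R^\times$. All representations are on $R$-modules and are smooth, that is, every vector has an
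open stabilizer.

Let $G$ be a totally disconnected locally compact group. A proper permutation module is a direct sum
of representations $R[G/K]$ with $K$ compact and open. One says that $G$ has type $\FP_n$ over $R$ if
the trivial representation has a resolution by proper permutation modules which are finitely generated
in degrees $\leq n$ \cite{CaCo}. For discrete groups this is the usual notion. Type $\FP_1$ is
equivalent to compact generation, and for compactly generated groups type $\FP_n$ is invariant under
quasi-isometries \cite[\S 5]{CaCo}. Hence
\begin{equation}\label{eq:cocpt}
\phi_R (H) = \phi_R (G) \quad \text{for every closed cocompact subgroup } H \subset G .
\end{equation}

For a representation $M$ of $G$ and a subgroup $H$, we let $M(H)$ be the span of the vectors $hm - m$
with $h \in H, m \in M$, and we write $M_H = M / M(H)$. If $K \subset G$ is a pro-$p$ group, then
averaging over $K$ is an idempotent operator on $M$, with image $M^K$ and kernel $M(K)$. Suppose that
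every finite subset of $H$ lies in a pro-$p$ subgroup of $G$. Then $M \mapsto M_H$ is a filtered
colimit of exact functors, so it is exact (as in \cite[\S 2]{BeZe}). In particular:
\begin{equation}\label{eq:coinv}
M(H)_H = 0, \text{ and the property } M_H = 0 \text{ passes to $H$-subquotients of } M .
\end{equation}

We use the standard properties of cohomology with compact supports \cite[Chapters II--III]{KaSc}. It
vanishes on $\R^m$ in degrees $> m$. For an affine map $\beta$ and a sheaf $\mc F$, the stalks of
$R^i \beta_! \mc F$ are the groups $H^i_c$ of the fibers of $\beta$, and there is a Leray spectral
sequence.

\begin{lem}\label{lem:line}
Let $\mc E$ be a sheaf on $\R$ which is a quotient of the constant sheaf with stalk $M$. The induced map
$M = H^1_c (\R,M) \to H^1_c (\R,\mc E)$ is surjective. It annihilates every $m \in M$ whose image in
$\mc E$ vanishes on a half-line.
\end{lem}
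\begin{proof}
The first claim holds because $H^2_c$ vanishes on $\R$. For $m$ as in the second claim, the associated
map from the constant sheaf $R$ to $\mc E$ factors through the constant sheaf on a closed half-line.
That sheaf has no compactly supported cohomology.
\end{proof}

We will also integrate against the Euler characteristic. Let $f$ be a function from a semialgebraic set
to an abelian group, with finitely many values and semialgebraic level sets. Then
$\int f = \sum_a \mathrm{eu}(f^{-1}(a)) \, a$, where eu is the additive Euler characteristic for which
an open cell of dimension $i$ counts $(-1)^i$. This integral satisfies Fubini's theorem for
semialgebraic maps \cite[\S 4.2]{Dri}. A half-open interval has Euler characteristic zero, so
\begin{equation}\label{eq:euler}
\int f = 0 \quad \text{if $f$ is a left continuous step function with bounded support}
\end{equation}
on $\R$ or on $\R_{>0}$. The same goes for right continuous functions on $\R$.

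\section{Unipotent groups with a torus action}
\label{sec:uni}

To treat the local and the global problem together, we allow several fields. Let $F_1, \ldots, F_s$ be
non-archimedean local fields of residual characteristic $p$, with uniformizers $\varpi_i$ and normalized
valuations val. Let $\mc U_i$ be a split unipotent $F_i$-group with an action of a split torus
$\mc T_i$. We write
\[
U = \prod\nolimits_i \mc U_i (F_i), \quad T = \prod\nolimits_i \mc T_i (F_i), \quad
\Lambda = \bigoplus\nolimits_i X_* (\mc T_i), \quad \mf a = \Lambda \otimes \R ,
\]
and we embed $\Lambda$ in $T$ by $(\lambda_i)_i \mapsto (\lambda_i (\varpi_i^{-1}))_i$. We fix a subgroup
$Q \subset \Lambda$, of rank $r$, and we put $A = Q \otimes \R \subset \mf a$.

\subsection{Iwahori decompositions} \

Since $\mc U_i \rtimes \mc T_i$ is split solvable, we can embed it in some $GL_d$ so that $\mc U_i$ is
upper unitriangular and $\mc T_i$ is diagonal \cite[\S 15]{Bor}. An element $u \in U$ is then determined
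by its entries $u_e \in F_i$, where $e = (i,a,b)$ and $a < b$. The position $e$ has height $h(e) = b-a$,
and $\mc T_i$ acts on it by a character $\alpha_e$, which we regard as an element of $\mf a^*$. Both
$h$ and $\alpha$ are additive under matrix multiplication.

For any subset $\Psi \subset \mf a^*$ which is closed under addition, we have the closed subgroup
\[
U_\Psi = \{ u \in U : u_e = 0 \text{ whenever } \alpha_e \notin \Psi \} .
\]
This gives a group $U_\rho$ for every ray $\rho = \R_{>0} \alpha$, including $U_0$ for $\alpha = 0$. Only
finitely many of these are nontrivial. For $v \in \mf a$ we denote by $U_v^+, L_v$ and $U_v^-$ the groups
$U_\Psi$ defined by $\alpha (v) > 0$, $\alpha (v) = 0$ and $\alpha (v) < 0$. Notice that $L_v$ normalizes
$U_v^\pm$. The groups
\[
U^{(j)} = \{ u \in U : u_e = 0 \text{ whenever } h(e) < j \} \qquad (j \geq 1)
\]
satisfy $[U,U^{(j)}] \subset U^{(j+1)}$. Finally, for $c \in \Z$ and $x \in A$ we put
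\[
K_x = K_x^c = \{ u \in U : -\val (u_e) < \alpha_e (x) + c \, h(e) \text{ for all } e \} .
\]
This is an open pro-$p$ subgroup of $U$, and $q K_x q^{-1} = K_{x+q}$ for $q \in Q$. The group
$K^0 = K_x \cap U_0$ does not depend on $x$. As $U = \bigcup_c K_0^c$, coinvariants are exact for every
subgroup of $U$.

We call a subgroup $H \subset U$ \emph{decomposable} if, for all $v \in \mf a$, the multiplication map
\begin{equation}\label{eq:iwahori}
(H \cap U_v^+) \times (H \cap L_v) \times (H \cap U_v^-) \to H
\end{equation}
is a homeomorphism.

\begin{lem}\label{lem:dec}
\enuma{
\item The groups $U, U_\Psi, U^{(j)}, K_x$ and all their intersections are decomposable.
\item Every decomposable group $H$ is generated by the $H \cap U_\rho$, where $\rho$ runs through
the rays in $\mf a^*$.
\item For decomposable $H$, the groups $H \cap U_v^+$ and $H \cap U_v^-$ generate a normal subgroup of $H$.
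\item If $z \in A$ lies on the segment from $y$ to $x$, then $K_z \subset K_y K_x$.
\item $K_{z + tv} \subset U_v^+ K_z$ for all $z,v \in A$ and $t \geq 0$.
}
\end{lem}
\begin{proof}
(a) A tuple of unitriangular matrices has a unique factorization $u_+ u_0 u_-$ in which the three factors
have their nonzero entries at the positions with $\alpha_e (v) > 0$, $=0$ and $<0$. Indeed, one solves for
these entries by induction on the height, and they are polynomials in the entries of the product. The same
induction shows that the factors inherit the conditions on entries which define $U_\Psi, U^{(j)}$ and $K_x$.
It remains to see that the factors of an element of $U$ lie in $U$. Only the signs of the $\alpha_e (v)$
matter, so we may take $v \in \Lambda$. Then we can invoke \cite[Proposition 2.1.12]{CGP}: a connected
solvable group is the product of the contracted, the centralized and the expanded subgroup of any
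cocharacter.\\
(b) Consider the finite set of weights $\alpha_e$ for which $u_e$ is not identically zero on $H$. If it lies
in one ray, there is nothing to prove. Otherwise there is a $v$ on which these weights do not all have the
same sign $+,0,-$. The three factors in \eqref{eq:iwahori} are decomposable and have fewer weights, so we
can use induction.\\
(c) This holds because $H \cap L_v$ normalizes $H \cap U_v^\pm$.\\
(d) Take $v = x-y$. Then $K_z \cap U_v^+$ lies in $K_x$, while $K_z \cap L_v$ and $K_z \cap U_v^-$ lie in
$K_y$. Hence $K_z \subset K_x K_y$, and we take inverses.\\
(e) Both $K_{z+tv} \cap L_v$ and $K_{z+tv} \cap U_v^-$ are contained in $K_z$.
\end{proof}

For $v \in A$ we let $N_v$ be the group generated by $U_v^+$ and $U_v^-$. By Lemma \ref{lem:dec} it is
normal in $U$, and it is generated by the $U_\rho$ with $\rho (v) \neq 0$. In particular there are only
finitely many different groups $N_v$.

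\subsection{The abelianization} \

In characteristic $p$, a closed subgroup of $U$ like $\overline{[U,U]}$ need not be the group of rational
points of an algebraic subgroup. The next result makes up for that. Its proof uses discrete derivatives of
polynomial maps into nilpotent groups, compare \cite{Lei}.

\begin{prop}\label{prop:normal}
Every closed normal $T$-stable subgroup $D$ of $U$ is decomposable.
\end{prop}
\begin{proof}
We first prove the following claim. Let $\gamma : F_i \to \mc U_i (F_i)$ be a map with polynomial entries,
and suppose that its image $\bar \gamma (\tau)$ in $U/D$ converges as $|\tau| \to \infty$. Then
$\bar \gamma$ is constant.

Fix $b \geq 0$ and consider the maps with $\deg \gamma_e \leq b \, h(e) - l$ for all $e$, where $l \geq 0$.
Every $\gamma$ satisfies this with $l = 0$ and $b$ large, and for large $l$ it forces $\gamma = 1$. We argue
by descending induction on $l$. For $\eta \in F_i$, the map
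\[
\tau \mapsto \gamma (\tau + \eta) \gamma (\tau)^{-1} =
1 + \big( \gamma (\tau + \eta) - \gamma (\tau) \big) \gamma (\tau)^{-1}
\]
satisfies the bound with $l+1$, because the entries of $\gamma^{-1}$ have degree at most $b \, h(e)$. Its
image in $U/D$ tends to 1 at infinity, so by induction that image is identically 1. This proves the claim.

Let $\lambda \in X_* (\mc T_i)$ and $u \in D$, and write $u = u_+ u_0 u_-$ according to \eqref{eq:iwahori}
for $U$ and $\lambda$. The map $\gamma (\tau) = \lambda (\tau) u_+ \lambda (\tau)^{-1}$ extends to a
polynomial map on $F_i$, with $\gamma (0) = 1$. For $\tau \neq 0$ we have
\[
\gamma (\tau) \cdot u_0 \cdot \lambda (\tau) u_- \lambda (\tau)^{-1} \in D ,
\]
and the third factor tends to 1 as $|\tau| \to \infty$. So $\bar \gamma$ converges to the image of
$u_0^{-1}$. By the claim $\bar \gamma = 1$, which shows that $u_+, u_0$ and $u_-$ lie in $D$.

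For general $v \in \mf a$ we may again assume that $v = (\lambda_i)_i \in \Lambda$. The factors $u_\pm$ for
$v$ are the products of the factors $u_\pm$ for the separate $\lambda_i$, so they lie in $D$.
\end{proof}

Put $V = U / \overline{[U,U]}$ and let $V_\rho$ be the image of $U_\rho$ in $V$. By Proposition
\ref{prop:normal}, the image in $V$ of a closed decomposable group is the direct product of the images of the
three factors in \eqref{eq:iwahori}. Iterating this as in the proof of Lemma \ref{lem:dec}.b, we obtain an
isomorphism of locally compact groups
\begin{equation}\label{eq:V}
V = \prod\nolimits_\rho V_\rho .
\end{equation}
If $\rho \neq 0$ and $V_\rho$ is compact, then $V_\rho$ is trivial. Indeed, it is then the image of a
compact subset of $U_\rho$, and suitable $\Lambda$-conjugates of that set shrink to $\{1\}$.

\begin{defn}
Let $\Delta$ be the set of rays $\rho$ for which $V_\rho$ is not compact. We say that $\Delta$ is
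\emph{$n$-tame on $A$} if no sum $\alpha_1 + \cdots + \alpha_m$, with $1 \leq m \leq n$ and each $\alpha_i$
in a ray from $\Delta$, vanishes on $A$.
\end{defn}

If $0 \notin \Delta$, then $K^0$ surjects onto $V_0$ for all sufficiently large $c$.

\begin{lem}\label{lem:contr}
Assume that $K^0$ surjects onto $V_0$. Let $D \subset U$ be closed, normal and $T$-stable and let $v \in A$.
Suppose that every $\rho \in \Delta$ satisfies $\rho (v) > 0$ or $U_\rho \subset D$. Then, for any
$x \in A$, the images of the groups $K_{x + tv}$ in $U/D$ increase with $t \in \R$ and their union is $U/D$.
\end{lem}
\begin{proof}
By Proposition \ref{prop:normal} the group $H = U_v^+ K^0 D$ can be written as
\[
H = U_v^+ \cdot K^0 (D \cap L_v) \cdot (D \cap U_v^-) .
\]
In view of \eqref{eq:iwahori} it is closed. By assumption it surjects onto $V$, so it is dense in the
nilpotent group $U$. Hence $H = U$, which means that $U_v^- \subset D$ and $L_v \subset K^0 D$.
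Consequently $K_{x+tv}$ has the same image in $U/D$ as $(K_{x+tv} \cap U_v^+) K^0$. These groups increase
with $t$, and their union is $U_v^+ K^0$.
\end{proof}

\section{Sheaves on the apartment}
\label{sec:sheaves}

Consider the hyperplanes in $A$ on which a nonconstant $\alpha_e$, or a coordinate with respect to a fixed
basis of $Q$, takes an integral value. They cut $A$ into bounded relatively open convex cells. The group $Q$
permutes these freely, with finitely many orbits. The group $K_x$ only depends on the cell $\sigma$ which
contains $x$, and we also call it $K_\sigma$. Since the inequalities defining $K_x$ are strict,
\[
K_x \subset K_y \quad \text{for all } y \text{ sufficiently close to } x .
\]
Let $M$ be a representation of $U$. By the above, the submodules $M(K_x)$ are the stalks of a subsheaf of the
constant sheaf $M$ on $A$. We denote the quotient sheaf by $\mc F_M$, or by $\mc F_M^c$ if $c$ has to be
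specified. Its stalk at $x$ is $M_{K_x}$, and the functor $M \mapsto \mc F_M$ is exact. Every $m \in M$ defines
a global section of $\mc F_M$.

\subsection{Sections with compact support} \

For a linear subspace $W \subset A$ we put
\[
M[W] = \bigcap\nolimits_{v \in W \setminus \{0\}} M(U_v^+) ,
\]
with the convention $M[0] = M$.

\begin{prop}\label{prop:lift}
Let $E \subset A$ be a translate of $W$.
\enuma{
\item For $m \in M[W]$ and a compact set $B \subset A$, the section of $\mc F_M$ defined by $m$ has
compact support on $E + B$.
\item The resulting map $M[W] \to H^0_c (E,\mc F_M)$ is surjective.
}
\end{prop}
\begin{proof}
(a) Suppose that the support contains an unbounded sequence $(x_l)$ in $E+B$. Passing to a subsequence, we may
assume that $|x_l| \to \infty$ and that $x_l / |x_l|$ converges to some $v \in W \setminus \{0\}$. Then
$\alpha_e (x_l) \to \infty$ whenever $\alpha_e (v) > 0$. So every element of $U_v^+$ lies in $K_{x_l}$ for
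large $l$. As $m$ is a finite sum of terms $u m' - m'$ with $u \in U_v^+$, it lies in $M(K_{x_l})$ for large
$l$. That is a contradiction.\\
(b) Let $e_x$ be the operator of averaging over $K_x$, and identify $M_{K_x}$ with $e_x M$. An element of
$H^0_c (E,\mc F_M)$ then becomes a compactly supported function $f : E \to M$, which is constant on the
intersection of $E$ with any cell, and which satisfies
\begin{equation}\label{eq:section}
f(z') = e_{z'} f(z) \quad \text{for all } z \in E \text{ and all } z' \in E \text{ sufficiently close to } z .
\end{equation}
In particular $f(z)$ is fixed by $K_z$. We will show that the Euler integral $m = \int_E f$ is a preimage of $f$.

Fix $y \in E$ and a unit vector $w \in W$. Take $z = y + tw$ with $t > 0$ and $z' = z - \epsilon w$ with
$\epsilon > 0$ small. Lemma \ref{lem:dec}.d gives $K_{z'} \subset K_y K_z$, so $e_y g f(z) = e_y f(z)$ for all
$g \in K_{z'}$. With \eqref{eq:section} we find $e_y f(z') = e_y f(z)$. Thus $t \mapsto e_y f(y + tw)$ is left
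continuous on $\R_{>0}$, and by \eqref{eq:euler} its integral is zero. Fubini's theorem for the radial
projection of $E \setminus \{y\}$ yields
\[
e_y m = \int_E e_y f = e_y f(y) = f(y) .
\]
So the section defined by $m$ restricts to $f$ on $E$.

Now fix $v \in W \setminus \{0\}$. By Lemma \ref{lem:dec}.e and \eqref{eq:section}, $f(z + \epsilon v)$ and
$f(z)$ have the same image in $M_{U_v^+}$ for small $\epsilon > 0$. Hence the image of $f$ in $M_{U_v^+}$ is
right continuous on every line parallel to $v$. By \eqref{eq:euler} and Fubini's theorem its integral over $E$
vanishes. This says that $m \in M(U_v^+)$.
\end{proof}

\subsection{A vanishing theorem} \

\begin{thm}\label{thm:van}
Let $W \subset A$ be a linear subspace and let $E$ be a translate of $W$. Suppose that $M_{N_v} = 0$ for all
$v \in W \setminus \{0\}$. Then $H^i_c (E,\mc F_M) = 0$ for all $i > 0$.
\end{thm}
\begin{proof}
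We use induction on $\dim W$, the case $W = 0$ being trivial. Notice that by \eqref{eq:coinv} the assumption on
$M$ passes to subquotients.

Let $Y$ be a hyperplane in $W$ and let $\beta : E \to \R$ be an affine map whose fibers are translates of $Y$.
By the induction hypothesis $R^i \beta_! \mc F_M = 0$ for $i>0$, so
\[
H^i_c (E,\mc F_M) = H^i_c (\R, \beta_! \mc F_M) .
\]
This vanishes for $i \geq 2$, and it remains to deal with $i = 1$. By Proposition \ref{prop:lift},
$\beta_! \mc F_M$ is a quotient of the constant sheaf $M[Y]$. Lemma \ref{lem:line} provides a surjection
\begin{equation}\label{eq:surj}
M[Y] \to H^1_c (E,\mc F_M) .
\end{equation}
Let $J_Y$ be the group generated by the $U_\rho$ such that $\rho$ vanishes on $Y$ but not on $W$. It lies in
$L_v$ for every $v \in Y$, so it normalizes $U_v^+$ and it stabilizes $M[Y]$. Let $u$ be an element of one of
these $U_\rho$. On $E$, every weight in $\rho$ is a nonconstant affine function of $\beta$, and their slopes
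all have the same sign. Therefore $u \in K_x$ for all $x \in E$ with $\beta (x)$ in a certain half-line. For
$m \in M[Y]$, the section $um - m$ of $\beta_! \mc F_M$ vanishes on that half-line. By Lemma \ref{lem:line},
\eqref{eq:surj} annihilates it. We conclude that
\begin{equation}\label{eq:quot}
H^1_c (E,\mc F_M) \text{ is a quotient of } M[Y]_{J_Y} , \text{ for every hyperplane } Y \subset W .
\end{equation}
We still have to choose $Y$. There are only finitely many pairs $(Y,j)$ for which $J_Y \cap U^{(j)}$ is
nontrivial. We prove that $H^1_c (E,\mc F_M) = 0$ by a second induction, on the number of pairs for which this
group acts nontrivially on $M$. If there are none, then $N_v$ acts trivially for all $v \in W$, so $M = 0$.
Otherwise we choose such a pair with $j$ maximal, and we write $Z = J_Y \cap U^{(j)}$.

We claim that the action of $Z$ on $M$ commutes with that of $U$. By Lemma \ref{lem:dec}.b it suffices to show
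that $[z,u]$ acts trivially for all $z \in Z$ and $u \in U_\rho$, where $\rho$ is any ray. This commutator lies
in $U^{(j+1)}$.
\begin{itemize}
\item Suppose that $\rho$ vanishes on $Y$. Apply Lemma \ref{lem:dec}.b--c to the group $U_\Psi$, where $\Psi$ is
the annihilator of $Y$, and to a vector in $W \setminus Y$. That shows that $J_Y$ is normal in $U_\Psi$. Hence
$[z,u] \in J_Y \cap U^{(j+1)}$, which acts trivially by the maximality of $j$.
\item Otherwise there is a $v \in Y$ with $\rho (v) > 0$. Then $z \in L_v$ and $u \in U_v^+$, so $[z,u]$ lies in
$U_v^+ \cap U^{(j+1)}$. By Lemma \ref{lem:dec}.b that group is generated by the $U_{\rho'} \cap U^{(j+1)}$ with
$\rho' (v) > 0$. Each of these is contained in $J_{Y'} \cap U^{(j+1)}$ for $Y' = W \cap \ker \rho'$, so it acts
trivially.
\end{itemize}
This proves the claim. Consequently
\[
0 \to M(Z) \to M \to M_Z \to 0
\]
is an exact sequence of $U$-representations. The second induction hypothesis applies to $M_Z$. Write
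$M' = M(Z)$. By \eqref{eq:coinv} neither $M'$ nor its $Z$-submodule $M'[Y]$ has nonzero $Z$-coinvariants. As
$Z \subset J_Y$, \eqref{eq:quot} shows that $H^1_c (E,\mc F_{M'}) = 0$. The long exact cohomology sequence now
gives $H^1_c (E,\mc F_M) = 0$.
\end{proof}

We combine this with Lemma \ref{lem:contr}.

\begin{prop}\label{prop:tame}
Suppose that $n \geq 1$, that $\Delta$ is $n$-tame on $A$, and that $c$ is so large that $K^0$ surjects onto
$V_0$. If $M_U = 0$, then $H_c^{r-j} (A,\mc F_M) = 0$ for all $j < n$.
\end{prop}
\begin{proof}
For each of the finitely many normal subgroups $N_v$ there is an exact sequence
$0 \to M(N_v) \to M \to M_{N_v} \to 0$. Using these one after another, with \eqref{eq:coinv}, we obtain a finite
filtration of $M$ such that on every subquotient each $N_v$ acts either trivially or without nonzero
coinvariants. So we may assume that $M$ itself is nonzero and has this property. Put
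\[
W = \{ v \in A : N_v \text{ acts trivially on } M \} .
\]
This is a linear subspace, namely the common kernel in $A$ of the rays $\rho$ for which $U_\rho$ acts
nontrivially. We have $M_{N_v} = 0$ for all $v \in A \setminus W$.

Assume first that $W$ has codimension at least $n$ in $A$. Choose a linear projection $A \to W$. Theorem
\ref{thm:van} applies to all its fibers. By the Leray spectral sequence $H^i_c (A,\mc F_M) = 0$ for
$i > \dim W$, and in particular for $i > r-n$.

Now assume that $W$ has codimension at most $n-1$. The rays in $\Delta$ that vanish on $W$ restrict to a subspace
of $A^*$ of dimension at most $n-1$. If 0 were in the convex hull of these restrictions, then by
Carath\'eodory's theorem it would be in the convex hull of at most $n$ of them, contrary to $n$-tameness. Hence
there is a $v \in A$ on which all these rays are positive. Let $D$ be the closure of the group generated by the
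$N_w$ with $w \in W$. It acts trivially on $M$, and Lemma \ref{lem:contr} applies to $D$ and $v$. It says that,
for every $x \in A$, the modules $M(K_{x+tv})$ increase with $t$ and have union $M(U) = M$.

If $v = 0$, this means that $\mc F_M = 0$. Otherwise we restrict $\mc F_M$ to a line $x + \R v$. There every
$m \in M$ defines a section which vanishes on a half-line, so $H^1_c = 0$ by Lemma \ref{lem:line}. Suppose that
there is a nonzero section with compact support on this line, and let $t$ be the minimum of its support. Near $t$
it is defined by some $m \in M$. Then $m \in M(K_{x + (t - \epsilon)v}) \subset M(K_{x+tv})$ for small
$\epsilon > 0$, a contradiction. Thus $H^0_c = 0$ as well. The Leray spectral sequence for $A \to A / \R v$ shows
that $H^i_c (A,\mc F_M) = 0$ for all $i$.
\end{proof}

\section{Finiteness properties}
\label{sec:fin}

\subsection{Extensions of a lattice by a unipotent group} \

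Let $G = U \rtimes Q$. All its compact subgroups lie in $U$ and are pro-$p$. Hence $\Hom_G (R[G/K],-)$ is given
by averaging over $K$, so it is exact and commutes with filtered colimits. In particular proper permutation
modules are projective.

We orient the cells of $A$ in a $Q$-invariant way, giving all $r$-dimensional cells the orientation of $A$.
As $\mc F_M$ is constant on each cell, $H^*_c (A,\mc F_M)$ is the cohomology of the cellular cochain complex
\begin{equation}\label{eq:cochain}
\bigoplus\nolimits_{\dim \sigma = 0} M_{K_\sigma} \to \cdots \to \bigoplus\nolimits_{\dim \sigma = r} M_{K_\sigma} .
\end{equation}
Its differential consists of the projections $M_{K_\sigma} \to M_{K_\tau}$, for $\sigma$ a face of $\tau$,
multiplied by the incidence numbers. In the same way we build a chain complex
\[
C_j^c = \bigoplus\nolimits_{\dim \sigma = r-j} R[U / K^c_\sigma] .
\]
Here $U$ acts by left translation, and $q \in Q$ sends $u K_\sigma$ to $q u q^{-1} K_{\sigma + q}$. Thus $C^c_*$
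is a complex of finitely generated proper permutation modules for $G$. We augment it by sending every basis vector
of $C_0^c$ to $1 \in R$.

For $c \leq c'$ there is a natural chain map $C^c_* \to C^{c'}_*$. The colimit $C^\infty_*$ is the complex
\eqref{eq:cochain} for the trivial representation, regraded. It computes $H^{r-*}_c (A,R)$, so it is a resolution
of $R$. Since $(R[U/K] \otimes_R M)_U = M_K$, we have
\begin{equation}\label{eq:tensor}
H_j \big( (C^c_* \otimes_R M)_U \big) = H_c^{r-j} (A,\mc F^c_M) .
\end{equation}

\begin{thm}\label{thm:main}
Let $n \geq 1$. The group $U \rtimes Q$ has type $\FP_n$ over $R$ if and only if $\Delta$ is $n$-tame on $A$.
\end{thm}
\begin{proof}
Suppose that $\Delta$ is $n$-tame on $A$, and take $c$ as in Proposition \ref{prop:tame}. Let $\mc H$ be the space
of locally constant compactly supported functions $U \to R$, on which $U$ acts by right translation. The
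unimodular group $U$ has a Haar measure with values in $\Z[1/p]$. Integration over cosets identifies $\mc H_K$ with
$R[U/K]$ and $\mc H_U$ with $R$, compatibly with the projections. So the complex \eqref{eq:cochain} for $\mc H$ is
$C^c_*$, and by Proposition \ref{prop:tame} for $\mc H (U)$ the kernel of the surjection $C^c_* \to C^\infty_*$ is
exact in degrees $< n$. It follows that
\[
C_n^c \to C_{n-1}^c \to \cdots \to C_0^c \to R \to 0
\]
is exact. Every representation is a quotient of a proper permutation module, so this can be extended to a resolution.
Hence $G$ has type $\FP_n$.

Conversely, suppose that $G$ has type $\FP_n$, with a resolution $P_* \to R$ as in the definition. We start with
the argument behind Brown's criterion \cite{Bro}. Fix $c$. By projectivity there are chain maps $f : C^c_* \to P_*$
and $g : P_* \to C^\infty_*$ over the identity of $R$, and $gf$ is homotopic to the natural map. The modules $C^c_j$
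and $P_0, \ldots, P_n$ are finitely generated. So there is a $c' \geq c$ such that, in degrees $\leq n$, the chain
map $g$ and the homotopy lift to $C^{c'}_*$, together with the identities that they satisfy.

Let $M$ be any $U$-representation with $M_U = 0$. The resolution $P_* \to R$ splits over $R$ and $U$-coinvariants are
exact, so the complex $(P_* \otimes_R M)_U$ is exact in all degrees. With \eqref{eq:tensor} we deduce that
\begin{equation}\label{eq:zero}
H_c^{r-j} (A,\mc F^c_M) \to H_c^{r-j} (A,\mc F^{c'}_M) \quad \text{is zero for all } j < n .
\end{equation}
Assume now that $\Delta$ is not $n$-tame on $A$. Choose $\alpha_i \in \rho_i \in \Delta$ such that
$\alpha_0 + \cdots + \alpha_m$ vanishes on $A$, with $m$ minimal. Then $m < n$ and the $\rho_i$ are distinct. By
Carath\'eodory's theorem and the minimality of $m$, the space $W = A \cap \bigcap_i \ker \alpha_i$ has codimension
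$m$ in $A$.

Since $V_{\rho_i}$ is not compact, its quotient by the image of $K_0^{c'} \cap U_{\rho_i}$ is a nonzero discrete
abelian $p$-torsion group. Let $\psi_i$ be a nontrivial character of that quotient, with values in the group
$\mu_{p^\infty}$ of $p$-power roots of unity. By \eqref{eq:V} there is a continuous character $\psi$ of $U$ which
equals $\psi_i$ on $U_{\rho_i}$ and is trivial on all other $U_\rho$. Let $M$ be the nonzero ring
$R \otimes_\Z \Z[\mu_{p^\infty}]$, on which $U$ acts via $\psi$. For $\zeta \in \mu_{p^\infty} \setminus \{1\}$ the
element $\zeta - 1$ is invertible in $M$. Hence $M_U = 0$, and $\mc F_M^c$ is the constant sheaf $M$ on the closed set
\[
X^c = \{ x \in A : \psi (K^c_x) = 1 \} =
\bigcap\nolimits_i \{ x \in A : \psi_i (K^c_x \cap U_{\rho_i}) = 1 \} .
\]
By construction $0 \in X^{c'} \subset X^c$. The group $K_x^c \cap U_{\rho_i}$ depends only on $\alpha_i (x)$. It
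increases with $\alpha_i (x)$, and if $\alpha_i |_A \neq 0$ these groups exhaust $U_{\rho_i}$. Thus $X^c = X^{c'} = A = W$
if $m = 0$. If $m > 0$, each of $X^c$ and $X^{c'}$ is given by inequalities $\alpha_i (x) \leq t_i$ with $t_i \in \R$,
for $i = 0,\ldots,m$. In both cases $X^c$ and $X^{c'}$ are products of $W$ with nonempty compact convex sets.
Therefore the restriction map
\[
H_c^{r-m} (X^c,M) \to H_c^{r-m} (X^{c'},M)
\]
is an isomorphism between two copies of $M$. This contradicts \eqref{eq:zero}.
\end{proof}

\subsection{Groups over local fields} \

Let $F, \mc G, \mc T$ and $\mc U$ be as in the introduction. We apply the above with $s=1$, so $U = \mc U (F)$ and
$\Lambda = X_* (\mc T)$.

\begin{lem}\label{lem:cocpt}
$U \rtimes \Lambda$ is a closed cocompact subgroup of $\mc G (F)$.
\end{lem}
\begin{proof}
The group $\mc G' = \mc G / \mc R_{us}(\mc G)$ is quasi-reductive \cite[Corollary B.3.5]{CGP}, and $\mc T$ maps
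isomorphically onto a maximal split torus of $\mc G'$ \cite[Lemma C.2.31]{CGP}. Torsors under split unipotent groups
over $F$ are trivial, so the open map $\mc G (F) \to \mc G' (F)$ is surjective. Its kernel lies in $U$. Hence we may
assume that $\mc G$ is quasi-reductive.

Then $\mc P = Z_{\mc G}(\mc T) \ltimes \mc U$ \cite[Proposition C.2.4]{CGP}. The Iwasawa decomposition
\cite[Theorem 4]{Sol} says that $\mc G (F)$ is the product of $\mc P (F)$ and a compact subgroup, and
$Z_{\mc G}(\mc T)(F) / \mc T (F)$ is compact by \cite[Lemma 3.3.a]{Sol}. Finally, $\Lambda$ is discrete and cocompact
in $\mc T (F)$.
\end{proof}

\begin{thm}\label{thm:local}
Let $\mc G$ be a connected linear algebraic group over a non-archimedean local field $F$ of residual characteristic
$p$. Then $\phi_R (\mc G (F)) = \delta_F (0) - 1$.
\end{thm}
\begin{proof}
By \eqref{eq:cocpt} and Lemma \ref{lem:cocpt} we may replace $\mc G (F)$ by $U \rtimes \Lambda$. Apply Theorem
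\ref{thm:main} with $Q = \Lambda$, and notice that $\Delta$ is $n$-tame on $\mf a$ if and only if $n < \delta_F (0)$.
\end{proof}

\begin{ex}\label{ex:insep}
Let $F$ have characteristic $p$ and let $b \in \{1,p\}$. We endow four-dimensional affine space with the group law
\[
(x,y,z,w)(x',y',z',w') = (x + x', y + y', z + z' + (x y')^b, w + w') .
\]
Call this group $\mc U_b$. Let $\mc T = GL_1^2$ act on the four coordinates with weights $\alpha$, $\beta$,
$b(\alpha + \beta)$ and $-\alpha - \beta$, where $\alpha, \beta$ is a basis of $X^* (\mc T)$. The algebraic groups
$\mc U_1$ and $\mc U_p$ have the same abelianization, with weights $\alpha, \beta, -\alpha - \beta$. For $b = 1$ these
give all of $\Delta$, so $(\mc U_1 \rtimes \mc T)(F)$ has finiteness length 2 over $R$. For $b = p$ the commutator
subgroup of $\mc U_p (F)$ is the subfield $F^p$ in the coordinate $z$. As $F / F^p$ is not compact, $\Delta$ also
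contains the ray through $\alpha + \beta$. So $(\mc U_p \rtimes \mc T)(F)$ has finiteness length 1 over $R$.
\end{ex}

\subsection{Arithmetic groups over function fields} \

Let $k$ be a global function field of characteristic $p$, with adele ring $\mathbb A$ and normalized absolute values
$|\cdot|_\nu$. Let $\mc G \subset GL_d$ be a connected linear algebraic $k$-group and let $X = X^*_k (\mc G)$ be its
lattice of $k$-rational characters. We denote by $\mc G (\mathbb A)^1$ the common kernel of the homomorphisms
$g \mapsto \prod_\nu |\chi (g_\nu)|_\nu$ with $\chi \in X$. By \cite[IV.1.3]{Oes}
\begin{equation}\label{eq:godement}
\mc G (\mathbb A)^1 / \mc G (k) \text{ is compact}
\end{equation}
whenever $\mc G$ is solvable. That is the only consequence of solvability which we need.

\begin{thm}\label{thm:global}
Suppose that $\mc G$ is solvable, or more generally that \eqref{eq:godement} holds. For every finite nonempty set of
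places $S$:
\[
\phi_R \big( \mc G (\mc O_S) \big) + 1 = \min \Big\{ \min_{\nu \in S} \, \delta_{k_\nu}(0) \, ,\;
\inf_{0 \neq \chi \in X \otimes \R} \, \sum_{\nu \in S} \delta_{k_\nu}(\chi) \Big\} .
\]
\end{thm}
\begin{proof}
Put $G_S = \prod_{\nu \in S} \mc G (k_\nu)$ and consider the homomorphism
\[
\theta : G_S \to \Hom (X,\R), \qquad \theta (g)(\chi) = \sum\nolimits_{\nu \in S} \log |\chi (g_\nu)|_\nu .
\]
Its values lie in $\Hom (X, \Z \log p)$, so $G_S^1 = \ker \theta$ is open in $G_S$. The group
$G_S^1 \times \prod_{\nu \notin S} \mc G (\mc O_\nu)$ is open in $\mc G (\mathbb A)^1$. Its orbits in
\eqref{eq:godement} are open, hence closed and compact. By the product formula its intersection with $\mc G (k)$ is
$\mc G (\mc O_S)$. Therefore $\mc G (\mc O_S)$ is discrete and cocompact in $G_S^1$.

For each $\nu \in S$ we choose $\mc T_\nu$ and $\mc U_\nu$ for the $k_\nu$-group $\mc G$, and we form
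$U, \Lambda, \mf a$ and $\Delta$ as in Section \ref{sec:uni}. Then $\Delta$ is the union of the sets $\Delta_\nu$ for
the separate places. By Lemma \ref{lem:cocpt}, $U \rtimes \Lambda$ is cocompact in $G_S$. Characters are trivial on $U$,
so the intersection of this group with the open normal subgroup $G_S^1$ is $U \rtimes Q$, where
$Q = \Lambda \cap \ker \theta$. It is closed and cocompact in $G_S^1$. Using \eqref{eq:cocpt} twice, we get
\[
\phi_R (\mc G (\mc O_S)) = \phi_R (G_S^1) = \phi_R (U \rtimes Q) .
\]
By Theorem \ref{thm:main}, this number plus one is the least $m \geq 1$ for which a sum of $m$ elements of rays from
$\Delta$ vanishes on $A = Q \otimes \R$.

Let $q_\nu$ be the cardinality of the residue field of $k_\nu$. The annihilator of $A$ in
$\mf a^* = \bigoplus_{\nu \in S} X^* (\mc T_\nu) \otimes \R$ consists of the elements
\[
\big( \log (q_\nu) \, \chi |_{\mc T_\nu} \big)_{\nu \in S} \quad \text{with} \quad \chi \in X \otimes \R .
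\]
The positive factors $\log q_\nu$ do not affect the number of terms needed. For $\chi = 0$, a shortest sum involves
only one place, and it has $\min_\nu \delta_{k_\nu}(0)$ terms. A nontrivial character of $\mc G$ is nontrivial on every
$\mc T_\nu$ \cite[Lemma C.2.31]{CGP}, so $X \otimes \R$ injects into $X^* (\mc T_\nu) \otimes \R$. Hence for
$\chi \neq 0$ every place contributes, and a shortest sum has $\sum_\nu \delta_{k_\nu}(\chi)$ terms.
\end{proof}

We conclude with an example which shows that $p$ has to be invertible in $R$.

\begin{ex}\label{ex:Abels}
Let $n \geq 2$ and let $\mc A \subset GL_{n+2}$ be Abels' group, which consists of the upper triangular matrices whose
first and last diagonal entries are 1. Let $\mc Z$ be its central subgroup in the top right corner, and put
$\mc G = \mc A / \mc Z$. At every place, $\Delta_\nu$ consists of the rays through the $n+1$ weights on the first
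superdiagonal. Up to scalars, the only linear relation between these weights is that their sum is zero. So
$\delta_{k_\nu}(0) = n+1$, while $\delta_{k_\nu}$ takes the value 1 on each of these weights. Theorem \ref{thm:global} gives
\[
\phi_R (\mc G (\mc O_S)) = \min \{ n, |S| - 1 \} .
\]
On the other hand $\mc G (\mc O_S) = \mc A (\mc O_S) / \mc Z (\mc O_S)$, and $\mc Z (\mc O_S) \cong \mc O_S$ consists of
commutators in $\mc A (\mc O_S)$. By the five-term exact sequence, $H_2 (\mc G (\mc O_S),\F_p)$ surjects onto the infinite
dimensional $\F_p$-vector space $\mc O_S$. Hence $\mc G (\mc O_S)$ does not have type $\FP_2$ over $\F_p$ or over $\Z$,
however large $n$ and $S$ are.
\end{ex}

\end{document}
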